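# Contact Anosov flows in dimension five are geodesic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a closed 5-manifold carries an Anosov Reeb flow, then its fundamental group is Gromov hyperbolic with boundary $S^2$, and the flow is the geodesic flow of this group up to orbit equivalence. No smoothness of the Anosov splitting, pinching, or symplectic filling is assumed. In particular, no closed orbit is contractible and the manifold is not simply connected.

## 1. Introduction

Klingenberg [Kl] proved that a metric with Anosov geodesic flow has no contractible closed geodesic, and exactly one closed geodesic in each nontrivial free homotopy class. Macarini and Paternain [MP] set out to extend such results to Anosov Reeb flows. Assuming a suitable symplectic filling, they obtained obstructions on the contact structure and exponential growth of closed orbits for all its nondegenerate Reeb flows. They recalled that it was not even known whether a simply connected closed manifold can carry an Anosov flow.

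The best previous results are the following.

- **Dimension three.** The fundamental group has exponential growth (Margulis; Plante–Thurston [PT]). Anosov Reeb flows are skew $\mathbb R$-covered (Barbot [Ba]), with a converse by Marty [Ma]. Many are not orbit equivalent to geodesic flows (Foulon–Hasselblatt [FH]). Every Reeb flow of an Anosov contact structure has positive entropy (Alves [A2]).
- **Dimension at least five.** Contact Anosov flows were classified when the splitting is $C^\infty$ (Benoist–Foulon–Labourie [BFL]) or the flow is uniformly quasiconformal (Sadovskaya [Sa]; see also [Fa, Ab]). Both hypotheses are destroyed by perturbation. To my knowledge, without such hypotheses it was not known in dimension five that the fundamental group is infinite.

Without the contact condition, exotic flows exist above dimension three; see for example [FMP].

**Theorem A.** *Let $\alpha$ be a $C^\infty$ contact form on a closed connected 5-manifold $M$ whose Reeb flow $\phi$ is Anosov. Put $\Gamma=\pi_1(M)$.*

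1. *$\Gamma$ is Gromov hyperbolic and $\partial\Gamma\cong S^2$.*
2. *The lifted flow makes $\widetilde M$ a $\Gamma$-equivariant principal $\mathbb R$-bundle over the space of ordered pairs of distinct points of $\partial\Gamma$. In particular, $\widetilde M$ is homeomorphic to $S^2\times\mathbb R^3$.*
3. *Taking free homotopy classes is a bijection from closed orbits, including iterates, to conjugacy classes of elements of infinite order.*
4. *Two such flows with isomorphic fundamental groups are orbit equivalent.*

The first consequence needs neither the filling nor the nondegeneracy assumed in [MP].

**Corollary B.** *For every smooth function $f>0$ on $M$, the Reeb flow of $f\alpha$ has topological entropy at least $h_{\rm top}(\phi)/\max f>0$.*

The recent preprint [OA] announces a proof of Cannon's conjecture: a hyperbolic group with boundary $S^2$ acts properly and cocompactly by isometries on $\mathbb H^3$. Only the next statement depends on it.

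**Corollary C** (given [OA]). *Every contact Anosov flow on a closed connected 5-manifold is orbit equivalent to the geodesic flow of a closed hyperbolic 3-orbifold. After passing to a cover of degree at most two, the orbifold is a manifold.*

I do not settle dimensions seven and higher. Theorem 3 below holds there with the same proof, but the later steps use planar topology.

**Method.** In constant curvature, holonomies between unstable leaves are Möbius maps. We recover this picture topologically. The contact condition says that the logarithmic scale factor of a holonomy has, up to bounded error, no critical points (§3). This yields a Koebe distortion theorem (§4). We then attach to each suitable disc in a stable leaf a dual domain in an unstable leaf; in the Möbius model it is the complementary disc. A parity argument shows that the two boundaries correspond monotonically (§§5–7). This forces every holonomy to extend to a homeomorphism of spheres (§8).

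I borrow Hamenstädt's leaf metrics [Ha], the Katok–Burns and Liverani comparison of temporal distance with $d\alpha$ [Li], Zalcman's rescaling, Pliss times, and discrete length–area estimates in the style of Pansu. Compactifying leaves to spheres is familiar from the quasiconformal case [Sa, Fa].

## 2. Leaves and holonomy

The bundles $E^s,E^u$ are transverse Lagrangian subbundles of $\ker\alpha$. A *leaf* is a strong stable or unstable manifold $W^s(x)$ or $W^u(x)$ with its intrinsic topology, so it is a plane. We write $\hat F=F\cup\{\infty\}$. A *domain* is a connected open set, and a *disc* is a closed Jordan disc. The letters $c,C$ denote positive constants, and $\asymp$ means equality up to bounded factors.

Replacing $\alpha$ by $-\alpha$ exchanges stable and unstable leaves. Every statement therefore has a mirror statement, which we use freely.

Rescale $\alpha$ so that $E^u$ and $E^s$ are expanded and contracted at exponential rate at least 2. On unstable leaves put
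$$d(x,y)=\sup_{t\in\mathbb R}e^{-t}\min\{1,d_u(\phi^tx,\phi^ty)\},$$
where $d_u$ is the Riemannian leaf distance. Use the mirror formula on stable leaves. This is a proper metric inducing the leaf topology. The map $\phi^t$ multiplies it by $e^t$ on unstable leaves and by $e^{-t}$ on stable leaves. Scaling and compactness of $M$ give:

- **(M1)** There is $Q\ge1$ such that, for $L\ge1$, a set of diameter at most $L\rho$ contains at most $CL^Q$ points that are $\rho$-separated.
- **(M2)** There are discs $\mathbb D(x,\rho)$ with $B(x,c\rho)\subset\mathbb D(x,\rho)\subset B(x,\rho)$.

By (M2), the diameter of any disc is comparable to that of its boundary.

A *germ* is a triple $z=(x,x',t)$ with $x'\in W^s(\phi^tx)$. Germs converge when their coordinates converge and the stable distance stays bounded. Put
$$\pi z=x,\quad \pi'z=x',\quad D(z)=t,\quad r(z)=\frac1{d(x,\phi^{-t}x')},\quad r'(z)=e^t\,r(z).$$

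For unstable leaves $F,F'$, the germs with $x\in F$ and $x'\in F'$ form a Hausdorff surface $Z(F,F')$. Weak stable holonomy makes $\pi$ and $\pi'$ local homeomorphisms. A *holonomy map* on $\Omega\subset F$ is a continuous section of $\pi$ over $\Omega$. We denote it by the resulting map $f:\Omega\to F'$ and regard $D,r,r'$ as functions on $\Omega$.

Germs can be composed and inverted, and inversion exchanges $r$ and $r'$. Two sections that agree at one point of a connected set agree on all of it. We call this *unique continuation*.

Germs with $r=\infty$ are *trivial*: they are the germs of the maps $\phi^t$, and they fill whole components. A nontrivial germ has the normalization
$$[z]=(\phi^{-\log r}x,\ \phi^{-\log r'}x')\in\Sigma:=\{(p,q):q\in W^s(p),\ d(p,q)=1\}.$$
The space $\Sigma$ is compact.

**Lemma 1.** *There is $\epsilon_0>0$ such that every nontrivial germ $z=(x,x',t)$ extends to an injective holonomy map $f$ on $\mathbb D(x,\epsilon_0r(z))$. On this disc,*
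$$|D-t|\le1,\qquad r\asymp r(z),\qquad d(fx_1,fx_2)\asymp e^td(x_1,x_2).$$
*Moreover $f(\mathbb D(x,\rho))\supset B(x',ce^t\rho)$ for $\rho\le\epsilon_0r(z)$.*

*Proof.* Flow the two leaves so that $r=1$ and $t=0$. Compactness of $\Sigma$ gives the extension and the first two estimates. For the estimates at a smaller scale, flow both leaves forward until that scale has a fixed small size. This increases $r$, and the set of germs with $r\ge c$ and $|D|\le1$ is compact. ∎

We call this local section the *cell* of $z$. Most of the paper is devoted to the following statement.

**Theorem D.** *Let $Z$ be a nontrivial component of $Z(F,F')$. Then $\pi$ and $\pi'$ embed $Z$ as the complements of points $q\in F$ and $q'\in F'$. The map $\pi'\pi^{-1}$ extends to a homeomorphism $\hat F\to\hat F'$ with $q\mapsto\infty$ and $\infty\mapsto q'$.*

## 3. The contact condition

**Lemma 2.** *Every nontrivial component $Z$ carries a smooth function $\tilde D$ and a complete smooth flow $\psi$ with*
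$$|\tilde D-D|\le C_0,\qquad \tilde D\circ\psi^s=\tilde D+s.$$
*For $|s|\le1$ we have $r(\psi^sz)\asymp r(z)$ and $d(\pi\psi^sz,\pi z)\le Cr(z)$, and likewise for $r',\pi'$. The constants do not depend on $Z$. In particular, $Z$ is a plane or an annulus.*

*Proof.* Give $Z$ the smooth structure pulled back from $F$. Fix a Riemannian metric on $M$ and a smooth plane field $E$ transverse to the weak unstable foliation. For $z=(x,x',t)$ put $b=\phi^{-t}x'\in W^s(x)$.

Suppose first that $r(z)$ is large, so that $b=\exp_xv$ with $\delta=|v|$ small. On the local weak unstable leaf of $b$, let $\theta$ be the function with $\theta(b)=t$ and $d\theta=-\alpha$. It is the flow time to $F'$. Let $y=\exp_xn$, with $n\in E_x$, be the point where $\exp_xE_x$ meets this local leaf. Let $\sigma:[0,1]\to M$ be the geodesic from $x$ to $y$, and set
$$u(z)=\theta(y)+\int_\sigma\alpha .$$
This is a smooth function of $x\in F$.

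Since $\alpha$ vanishes on $W^s(x)$, the difference $u-D$ is the integral of $\alpha$ over a loop through $x,y,b$ of length $O(\delta)$. For $w\in E^u_x$, the boundary terms in the first variation of $u$ cancel. This leaves $du(w)=\int_0^1d\alpha(J,\dot\sigma)$, where $J$ is the variation field. By continuity of $E^u$, we have $J=w+o(|w|)$, and $n-v$ is tangent to the weak unstable leaf up to $o(\delta)$. Hence, uniformly as $\delta\to0$,
$$u-D=O(\delta^2),\qquad du(w)=d\alpha(w,v)+o(\delta)|w|.\tag{1}$$

Now give $Z$ the metric $\|w\|=|d\phi^{-\log r(z)}w|$. Each cell is uniformly bi-Lipschitz to a piece of unstable leaf of definite size. So the metric is complete, and there is a partition of unity $\chi_i$, subordinate to the cells of points $z_i$, with bounded overlap and $\|d\chi_i\|\le C$. For a large constant $L$, put $T_i=L-\log r(z_i)$ and
$$\tilde D=\sum_i\chi_i\cdot(u\circ\phi^{T_i}),$$
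where the flow acts on both points of a germ. Then $|\tilde D-D|\le C_0$ and
$$d\tilde D=\sum_i\chi_i\,d(u\circ\phi^{T_i})+\sum_i(u\circ\phi^{T_i}-D)\,d\chi_i.$$

At a given $z$, the relevant $T_i$ differ from $T=L-\log r(z)$ by bounded amounts. Let $v,\delta$ refer to $\phi^Tz$. By (1), the invariance of $d\alpha$, and $\|w\|\le C|d\phi^Tw|$,
$$d\tilde D(w)=d\alpha(d\phi^Tw,v)+o(\delta)|d\phi^Tw|\qquad(L\to\infty).$$
The vector $v$ is nearly stable, and $d\alpha$ pairs $E^u$ and $E^s$ nondegenerately. Fixing $L$ large therefore gives $\|d\tilde D\|\ge c$. Let $\psi$ be the flow of a bounded smooth vector field on which $d\tilde D$ equals 1. The remaining estimates follow from Lemma 1. Finally, $Z$ is the product of $\mathbb R$ with a level set of $\tilde D$, which is a connected 1-manifold. ∎

## 4. Analogues of the theorems of Koebe and Fatou

**Theorem 3.** *If a holonomy map is defined and injective on $B(x,R)$, then $r(x)\ge cR$.*

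*Proof.* Suppose there are counterexamples $f_k$ on closed balls $\bar B(x_k,R_k)$ with $R_k/r(x_k)\to\infty$. Let $x_k^*$ maximize $(R_k-d(\cdot,x_k))/r$, with maximum $L_k\to\infty$. Then $r\ge r(x_k^*)/2$ on the ball of radius $L_kr(x_k^*)/2$ about $x_k^*$.

Flow the leaves so that $r(x_k^*)=2$ and $D(x_k^*)=0$, and pass to a limit of these germs. By Lemma 1 the limit germ continues along every path. It gives a holonomy map $f$ on a whole leaf $F$, with $1\le r<\infty$. The maps $f_k$ converge to $f$ and are uniformly open on compact sets, so $f$ is injective.

The germs of $f$ form a component $Z$, which we identify with $F$. Let $d'$ be the pullback by $f$ of the metric on $F'$. Injectivity of $\pi$ and (M1) give:

> $(*)$ A set of $d$-diameter at most $L\rho$ on which $r\ge\rho$ is covered by the cells of $CL^Q$ of its points.

The same holds for $d'$ and $r'$. For an arc $J\subset\{\tilde D=t\}$, put
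$$\ell=\operatorname{diam}_dJ,\qquad \ell'=e^{-t}\operatorname{diam}_{d'}J,\qquad m=\max_Jr.$$

*Step 1: for some constant $\Lambda$, always $\ell'\le\Lambda(\ell+m)$ and $\ell\le\Lambda(\ell'+m)$.*

Fix $\tau$ large and then $\Lambda\gg\tau^Q$. Put $R=\ell+m$ and suppose $\ell'>\Lambda R$. Flow each point of $J$ by $\psi^{-s}$ for $0\le s\le\tau$, stopping it if $r$ reaches $2R$. Each point moves at most $C\tau R$ in $d$. It moves at most $Ce^tR$ in $d'$, because $r'\asymp e^{t-s}r$.

By $(*)$, the stopping positions lie in $C\tau^Q$ cells. So the points of $J$ that get stopped lie in $C\tau^Q$ sets of $d'$-diameter at most $Ce^tR$. The $d'$-distance from a suitable point of $J$ ranges over $[0,e^t\ell']$, and its values at stopped points miss an interval of length $c\tau^{-Q}e^t\ell'$. Hence some subarc of that $d'$-diameter contains no stopped point. Its image $J_1$ under $\psi^{-\tau}$ satisfies
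$$R(J_1)\le C\tau R(J),\qquad \ell'(J_1)\ge c\,e^\tau\tau^{-Q}\ell'(J).$$

For large $\tau$ we can iterate, obtaining arcs $J_k$. Since $r\ge1$, property $(*)$ and connectedness give $\ell'(J_k)\le CR(J_k)^{Q+1}$. This is impossible once $ce^\tau\tau^{-Q}>(C\tau)^{Q+1}$.

If instead $\ell>\Lambda(\ell'+m)$, run the same iteration with the two projections exchanged and $\psi$ reversed. It gives arcs at levels $t+k\tau$ on which $r'=O((C\tau)^k)$. This contradicts $r'\asymp e^{t+k\tau}r\ge e^{t+k\tau}$.

*Step 2: for some constant $N$, always $\ell\le Nm$.*

Choose $s$ with $e^s=2\Lambda^2$. The arc $\psi^sJ$ satisfies
$$m(\psi^sJ)\le Cm,\qquad \ell(\psi^sJ)\ge\ell-Cm,\qquad \ell'(\psi^sJ)\le e^{-s}\ell'+Cm.$$
Step 1 for both arcs gives $\ell\le\Lambda^2e^{-s}\ell+Cm=\ell/2+Cm$.

*Step 3.* Since $Z$ is a plane, each level set of $\tilde D$ is a properly embedded line. Fix points on $n$ widely separated levels. For large $R$, each of them starts a level arc of diameter $R$. By Step 2 that arc contains a point with $r\ge R/N$. These $n$ points form a set of diameter at most $3R$, and no cell contains two of them. For large $n$ this contradicts $(*)$. ∎

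Call a connected subset $\gamma$ of an open set $\Omega$ a *$\kappa$-step at scale $\rho$* if $\operatorname{diam}\gamma\le\kappa\rho$ and $\operatorname{dist}(\gamma,\partial\Omega)\ge\rho/\kappa$. Theorem 3, Lemma 1 and (M1) give:

> **(K)** If $f$ is an injective holonomy map on $\Omega$, then $e^D$ and $r$ vary by a factor at most $C_\kappa$ along such a step, and $\operatorname{diam}f(\gamma)\le C_\kappa e^D\rho$.

**Lemma 4.** *Let $f$ be an injective holonomy map on a domain $\Omega$ whose complement in $\hat F$ has finitely many components. Let $q\in F$ be a non-isolated point of $\partial\Omega$. Every neighbourhood of $q$ contains a ray in $\Omega$ that converges to a point of $\partial\Omega$ and along which $f$ converges in $F'$.*

*Proof.* Let $x\in\Omega$ be near $q$, and put $\delta=\operatorname{dist}(x,\partial\Omega)$. The complement of $\Omega$ contains a continuum $K\subset B(x,3\delta)$ of diameter at least $\delta$. Fix a small $\epsilon>0$.

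Follow a path in $\mathbb D(x,C\delta)$ from $x$ to $K$ until the distance to $\partial\Omega$ first equals $\epsilon\delta$, at a point $x'$. Do the same along a path to a point of $K$ at distance at least $\delta/2$ from $x'$, detouring around $\mathbb D(x',\delta/4)$. This gives a point $x''$ with $d(x',x'')\ge c\delta$, where $c$ does not depend on $\epsilon$.

Iteration gives a binary tree of points $x_v$ at distance $\epsilon^{|v|}\delta$ from $\partial\Omega$, joined by steps at the corresponding scales. For small $\epsilon$, the balls $B(x_v,c\epsilon^{|v|}\delta)$ are disjoint. Put $\rho_v=e^{D(x_v)}\epsilon^{|v|}$. By Theorem 3, Lemma 1 and injectivity, the balls $B(fx_v,c\rho_v)$ are disjoint. By (K), the edges from $v$ to its children have images of diameter at most $C\rho_v$.

Put
$$R_v=3+d(fx_v,fx),\qquad w_v=\frac{\rho_v}{R_v\log R_v}.$$
Disjointness gives $\rho_v\le CR_v$. By (M1), at most $C2^{Qi}$ vertices have $R_v\asymp2^j$ and $\rho_v\asymp2^{j-i}$. Hence $\sum_v w_v^{Q+1}<\infty$, and Hölder's inequality gives $\sum_v2^{-|v|}w_v<\infty$.

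So $\sum w_v<\infty$ along some branch. The increments of $\log\log R_v$ are at most $Cw_v$, so $R_v$ is bounded on this branch. Therefore $\sum\rho_v<\infty$ on it, and $f$ converges. ∎

## 5. Boxes and John discs

Fix a base point $o\in M$, and put $F=W^u(o)$ and $G=W^s(o)$. A *corner over* $(x,y)\in F\times G$ is a germ $(x,a,D)$ with $a\in W^u(y)$. Put
$$b=\phi^{-D}a\in W^s(x),\qquad A=d(y,a).$$
Then $r=1/d(x,b)$. With time reversed, $(y,b,D)$ is a germ from $G$ to $W^s(x)$, and $1/A$ plays the role of $r$.

The corners form a Hausdorff space $\mathcal X$, and local product structure makes $\mathcal X\to F\times G$ a local homeomorphism. Over the axes $F\times\{o\}$ and $\{o\}\times G$ there are *degenerate* corners, with $D=0$ and $a=b$ equal to $x$ or $y$ respectively. The mirror of Lemma 1 gives:

> **(C)** A section of $\mathcal X$ over $K\times\{y\}$ on which $A\le R$ extends over $K\times\mathbb D(y,\epsilon_0/R)$.

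Let $U\subset F$ and $V\subset G$ be connected sets containing $o$. Call $U\times V$ a *box* if the degenerate corners extend to a continuous section over it. This section is unique. It gives a function $D(x,y)$ and holonomy maps
$$f_y:U\to W^u(y),\ x\mapsto a,\qquad g_x:V\to W^s(x),\ y\mapsto b.$$
A box can be *rebased*: for $y_*\in V$, the maps $f_yf_{y_*}^{-1}$ make $f_{y_*}(U)\times V$ a box based at $y_*$.

Let $K\subset F$ be a continuum containing $o$. By (C), the set of $y$ for which the degenerate corner over $(o,y)$ extends over $K\times\{y\}$ is open. Its component containing $o$ is the *dual* $K^*\subset G$. Then $K\times K^*$ is a box, and (C) gives
$$\max_K A(\cdot,y)\ge \frac{c}{\operatorname{dist}(y,\partial K^*)}\qquad(y\in K^*).\tag{2}$$
Likewise, a continuum in $G$ containing $o$ has a dual in $F$.

**Lemma 5.** *Let $U\times V$ be a box.*

(a) *All the maps $f_y$ and $g_x$ are injective.*

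(b) *If $U$ is a domain, then $V$ is bounded and $U\times\bar V$ is a box.*

*Suppose now that $U$ and $V$ are both domains.*

(c) *There is a largest domain $U'\supset U$ such that $U'\times V$ is a box. It is bounded and simply connected. We call it* maximal for $V$.

(d) *Let $y_*\in\partial V$. If $f_{y_*}$ is bounded on a connected set $S\subset U$ containing $o$, then $f_{y_*}|_S$ extends to an injective holonomy map near $\bar S$.*

*Proof.* (a) When $y$ moves slightly with $x$ fixed, $a$ moves in its own local weak stable leaf, in a way determined by $a$ alone. So $\{y:f_yx_1=f_yx_2\}$ is open and closed in $V$. Since $f_o$ is the identity, this set is empty for $x_1\ne x_2$.

(b) Theorem 3 at $o$ bounds $d(o,y)$. Since $D(o,y)=0$, property (K) bounds $A$ on $K\times V$ for every continuum $K\subset U$ containing $o$. By (2), $\bar V\subset K^*$.

(c) The sections of boxes $U_i\times V$ agree on overlaps, by unique continuation in $y$. So $U'$ exists, and it is bounded by (b). Let $J\subset U'$ be a Jordan curve. Let $K$ be the disc it bounds together with a path in $U'$ from $J$ to $o$. For $y\in V\cap K^*$, the image of the disc is the disc bounded by $f_y(J)$. So $\max_KA$ is bounded near each point of $V$. By (2), $V\subset K^*$, and hence $K\subset U'$.

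(d) Take $y_0\in V$ so close to $y_*$ that the cell $h$ of the germ $(y_*,y_0,0)$ is defined near the closure of $f_{y_*}(S)$. By unique continuation, $f_{y_*}=h^{-1}f_{y_0}$ on $S$. Since $\bar U\times V$ is a box, $f_{y_0}$ extends injectively near $\bar U$. Thus $h^{-1}f_{y_0}$ is the required extension. ∎

A *John ray* in an open set is a concatenation of paths that are $\kappa$-steps at scales $2^{-n}$, $n\ge0$, for a fixed $\kappa$. A *John disc* is a disc each of whose boundary points is the limit of a John ray in its interior, with a common $\kappa$ and a common starting point. The starting point can be any interior point.

**Lemma 6.** *Every point is interior to arbitrarily small John discs. Moreover, let $V'$ be a John disc and $K$ a continuum meeting its interior. Suppose $w\in\partial V'\setminus K$ lies in the closure of the unbounded component of the complement of $V'\cup K$. Then some John disc $V\supset V'$ contains $K$ in its interior and coincides with $V'$ near $w$.*

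*Proof.* Fix a small $\delta$ and put $K_0=K$. Let $K_{n+1}$ be a finite union of discs $\mathbb D(x,2^{-n}\delta)$ with $x\in K_n$, covering the $c2^{-n}\delta$-neighbourhood of $K_n$. After the first stage, assign to each disc a parent containing its centre. Let $K_\infty$ be the closure of $\bigcup K_n$.

Each point of $K_\infty$ is the limit of a chain of descendants, hence of a John ray. The closures of the families of descendants of the stage-$n$ discs cover $K_\infty$ by finitely many continua of diameter at most $C2^{-n}$. So $K_\infty$ is locally connected.

The locally connected continuum $V'\cup K_\infty$ contains a dense domain, so it has no cut point. Its outer boundary is therefore a Jordan curve [Ku, §61.II]. For small $\delta$, the disc bounded by this curve is the required $V$. For the first assertion, take $K$ to be a point and omit $V'$. ∎

## 6. The no-crossing principle

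We first show that where a box cannot be enlarged, there is a path of corners along which $D\to+\infty$.

**Lemma 7.** *Let $\beta\subset F$ be a continuum containing $o$, and $\mathcal B$ a John disc whose interior meets $\beta$. Let $V\subset\beta^*$ be a domain, and let $W\ne V$ be a component of $V\cap(\beta\cup\mathcal B)^*$.*

*There is a compact set $V_0\subset V$ with the following property. For every $R$, some path $[0,\infty)\to\mathcal X$ starts at a corner of the box over $\mathcal B\times W$, lies over $F\times V_0$, and satisfies $R\le r'<\infty$ and $D\to+\infty$.*

*Proof. Step 1: long paths on which $r$ decreases and $r'$ increases.*

Start in $W$ very near a point of $\partial W\cap V$. Using (M2), move towards a nearest point of $\partial W$ until the distance to $\partial W$ is halved, and repeat. This gives a John ray through points $y_k$ with $\operatorname{dist}(y_k,\partial W)\asymp2^{-k}$. Let $V_0\subset V$ be a compact neighbourhood of its closure. The constants below do not depend on $k$.

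The function $A$ is bounded on $\beta\times V_0$. So by (2), for large $k$ there is $x\in\partial\mathcal B$ with $A(x,y_k)\ge c2^k$. Applying (K) to $g_x$ gives $r(x,y_k)\ge C^{-k}$.

Take a John ray in $\mathcal B$ from a fixed $x_0\in\beta\cap\operatorname{int}\mathcal B$ to $x$, with successive step endpoints $x_j$. Let $z_j$ be the corner over $(x_j,y_k)$. Let $n$ be the first index for which the rest of the ray lies in the cell of $z_n$. Then $n\le Ck$. For $j\le n$ we have $r(z_j)\asymp2^{-j}$, by Theorem 3 and the minimality of $n$. By (K),
$$c2^k\le A(x,y_k)\le C+C\sum_{j\le n}r'(z_j).$$
Hence, for a fixed $\lambda>1$ close to 1, $\max_{j\le n}\lambda^{-j}r'(z_j)\to\infty$ as $k\to\infty$.

Call $j$ a *record* if $\lambda^{-j}r'(z_j)\ge\lambda^{-i}r'(z_i)$ for all $i\le j$. Consecutive values of $r'$ are comparable, so the number of records tends to infinity with $k$. At a record,
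$$r'(z_j)\ge c\lambda^j,\qquad \sum_{i\le j}r'(z_i)\le Cr'(z_j),\qquad A(z_j)\le Cr'(z_j).\tag{3}$$

*Step 2: repeating one segment forever.*

Choose, in this order, a large $C_1$, a small $\eta$, and a much smaller $\eta'$. Cover $\Sigma$ by finitely many sets of diameter less than $\eta'$. One of them, $\Sigma_0$, contains $[z_j]$ for arbitrarily many records belonging to a single $k$. Fix two such records $i<j$ with $j-i$ large. Let $\zeta$ be the path of germs from $z_i$ to $z_j$, and write $[z_i]=(p,q)$.

Call a corner $z$ *admissible* if $[z]$ is within $2\eta'$ of $(p,q)$ and $A(z)\le C_1r'(z)$. We join any admissible $z$ to a new corner $z^+$.

First make a small move in the cell of $z$, followed by a small move of $y$. By local product structure, we can arrange that some $\phi^s$ carries the pair $(x,b)$ to $(p',q)$, with $p'\in W^s(p)$ and $d(p,p')\le\eta$. The move of $y$ is available: by Lemma 1 it can displace $b$ by $ce^D/A\ge c/(C_1r)$, and only $C\eta/r$ is needed. It displaces $y$ by at most $C/r'(z)$.

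Next, normalize $\zeta$ so that it starts at $(p,q,0)$. Then $\pi\zeta$ has diameter at most $C$, so it lies in the image of the cell of $(p',p,0)$. Precomposing $\zeta$ with this cell and flowing back gives a copy of $\zeta$ that starts at our corner and keeps $y$ fixed. Let $z^+$ be its endpoint.

Precomposition displaces points in the stable direction by at most $C\eta$. The stable distance $1/r$ is at least $c$ along the normalized $\zeta$, and is comparable to $2^{j-i}$ at its end. So $r$ and $r'$ change along the copy as they do along $\zeta$, up to bounded factors. Also $[z^+]$ is within $\eta'$ of $[z_j]$ when $j-i$ is large. By (3), $A(z^+)\le CA(z)+Cr'(z^+)$.

Thus $z^+$ is admissible, $r'(z^+)\ge2r'(z)$, and $D(z^+)\ge D(z)+1$. Between $z$ and $z^+$, the functions $D$ and $\log r'$ drop by at most a constant depending on $\zeta$.

Iterate, starting from a record with normalization in $\Sigma_0$ and with $r'$ sufficiently large. The total displacement of $y$ is as small as we wish, and the resulting path has the required properties. ∎

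**Proposition 8.** *Let $U\times V$ be a box of domains, with $U$ maximal for $V$, and let $y_*\in\partial V$. Let $\beta:[-1,1]\to\bar U$ be a path with endpoints in $\partial U$ and interior in $U$, such that $f_{y_*}$ is bounded on its interior. Then there is no sequence of compact paths $\gamma_k$ in $U$ such that:*

1. *all $\gamma_k$ avoid a fixed neighbourhood of $\beta(\pm1)$;*
2. *$D(\cdot,y_*)\to+\infty$ at both endpoints of $\gamma_k$;*
3. *the mod 2 intersection number $\gamma_k\cdot\beta$ is 1.*

*Proof.* Suppose the $\gamma_k$ exist. By inserting a detour traversed twice, we may assume that $\beta$ passes through $o$. Put $f_*=f_{y_*}$, and let $\mathcal X_*$ be the space of corners based at $y_*$.

*Rebasing.* For $(x,y)\in U\times V$, the germ of $f_yf_*^{-1}$ at $f_*x$ is a corner $z(x,y)\in\mathcal X_*$, with
$$D(z(x,y))=D(x,y)-D(x,y_*).$$
Since $\bar U\times V$ is a box, the following hold uniformly for $y$ in compact subsets of $V$.

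- (i) $D(z(x,y))\to-\infty$ at the endpoints of $\gamma_k$.
- (ii) $r'(z(x,y))$ is bounded for $x\in U$.

For (ii), note that $f_y(U)$ is bounded. If $r'$ were very large somewhere, one cell of the inverse map would cover $f_y(U)$. Then $r'(z(o,y))=1/d(y,y_*)$ would be very large too.

*A path with two high ends.* Take $y_0\in V$ very near $y_*$. Let $\bar f=h^{-1}f_{y_0}$ be the extension of $f_*$ near $\beta$ from Lemma 5(d). Choose small John discs $\mathcal B_\pm$ around $\bar f\beta(\pm1)$ such that $\bar f^{-1}\mathcal B_\pm$ miss every $\gamma_k$.

Taking duals with base point $y_*$, we have $V\subset(\bar f\beta)^*$. Let $W_\pm$ be the component of $V\cap(\bar f\beta\cup\mathcal B_\pm)^*$ containing $y_0$. If $W_\pm=V$, then precomposition with $\bar f$ enlarges the box $U\times V$ across $\beta(\pm1)$, contrary to maximality. So Lemma 7 applies at both ends.

Build a path $\omega:\mathbb R\to\mathcal X_*$ as follows. Its middle part is $z(\beta,y_0)$, with endpoints added. It continues at both ends inside the boxes over $\mathcal B_\pm\times W_\pm$. It then follows the paths of Lemma 7, with $R$ larger than the bound in (ii) for their sets $V_0$. Its $G$-coordinate $y(\tau)$ stays in a compact subset of $V$, and $D(\omega(\tau))\to+\infty$ as $\tau\to\pm\infty$.

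Put $\gamma^\tau=z(\gamma_k,y(\tau))$. Both $\omega(\tau)$ and $\gamma^\tau$ lie in nontrivial components of the surface $Z(W^u(y_*),W^u(y(\tau)))$.

Outside the middle part, $\omega(\tau)\notin\gamma^\tau$. On the paths of Lemma 7 this follows from (ii). Over $\mathcal B_\pm\times W_\pm$, a coincidence would persist to $y=y_0$ by unique continuation in $y$. There it is excluded by the injectivity of $f_{y_0}$ and the choice of $\mathcal B_\pm$.

*Parity.* By (i), fix $k$ and a number $\mu$ such that, for all $\tau$, we have $D<\mu$ at the endpoints of $\gamma^\tau$ and $D(\omega(\tau))>\mu+4C_0$. An *ascent* is a path in the surface that starts at $\omega(\tau)$, stays in $\{D>\mu+2C_0\}$, and ends where $D>\max_{\gamma^\tau}D+2C_0$. The flow $\psi$ provides one.

When $\omega(\tau)\notin\gamma^\tau$, let $n(\tau)$ be the mod 2 intersection number of an ascent with $\gamma^\tau$. It does not depend on the ascent. Indeed, join two ascents at their common starting point and push the resulting path by $\psi^s$, $s\ge0$. It always avoids the endpoints of $\gamma^\tau$, its own endpoints avoid $\gamma^\tau$, and eventually it is disjoint from $\gamma^\tau$.

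By (C), compact parts of the surface persist when $y$ varies slightly. So $n$ is locally constant outside the middle part. For large $|\tau|$ the constant path is an ascent, so $n=0$. But across the middle part $n$ changes by $\gamma_k\cdot\beta=1$, a contradiction. ∎

## 7. The boundary correspondence

Let $V\subset G$ be a John disc with $o$ in its interior, and let $U=V^*\subset F$. By Lemma 5, $U$ is maximal for $\operatorname{int}V$, bounded and simply connected, and $\bar U\times\operatorname{int}V$ is a box. Call $y\in\partial V$ a *pole* of $x\in\partial U$ if $g_x$ is unbounded near $y$. Lemma 5(d) has two consequences.

- **(P1)** If $y$ is not a pole of $x$, then $g_x$ extends across $y$, and by (C) the section extends to a neighbourhood of $(x,y)$. So $A$, $1/r$ and $D$ are bounded near $(x,y)$.
- **(P2)** If $y$ is a pole of $x$, then $g_x$ is unbounded along a John ray to $y$. Otherwise it would extend across $y$, since $\operatorname{int}V$ is locally connected at $y$. By (K), $D(x,\cdot)$ is then unbounded above along this ray.

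**Lemma 9.** *Each $x\in\partial U$ has exactly one pole $p(x)$. The map $p:\partial U\to\partial V$ is continuous and nonconstant.*

*Proof.* If $x$ had no pole, the section would extend over $\{x\}\times V$, and $x$ would lie in $U$.

Suppose $x$ has two poles $y_1\ne y_2$. Let $\Omega\supset\operatorname{int}V$ be maximal for $U$. Since $\bar U\times\Omega$ is a box, both poles lie in $\partial\Omega$. John rays to them form a path $\gamma$, which contains a crosscut of $\Omega$ from $y_1$ to $y_2$.

Each side of this crosscut has a boundary point in $\partial\Omega\setminus\{y_1,y_2\}$. Near these two points, Lemma 4 gives rays disjoint from $\gamma$ along which $g_x$ is bounded. Join them inside $\Omega$ to a path $\beta$. As $\Omega$ is simply connected, all sufficiently long compact subpaths of $\gamma$ have odd intersection number with $\beta$. By (P2), this contradicts the mirror of Proposition 8.

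By (P1) the graph of $p$ is closed, so $p$ is continuous. Given $y\in\partial V$, Lemma 4 gives a ray in $U$, ending at some $x\in\partial U$, along which $f_y$ is bounded. By Lemma 5(d) and (C), $y$ is not a pole of $x$. So $p$ is not identically $y$. ∎

**Lemma 10.** *The map $p$ is onto. If the endpoints of two crosscuts of $U$ have four distinct images forming linked pairs in $\partial V$, then the crosscuts intersect.*

*Proof.* Identify $\partial V$ with $\mathbb R/\mathbb Z$, and extend $p$ continuously to a neighbourhood of $\partial U$. Accessible points are dense in $\partial U$, so there are crosscuts whose endpoints have different images. Let $\beta$ be any such crosscut.

Identify $U$ with $\mathbb R^2$ so that $\beta$ is the horizontal axis. Outside a large round disc $\Delta$, the map $p$ lifts to $\mathbb R$ on each closed half-plane. Let $v_1,v_2$ be the increments of these lifts from the left end of $\beta$ to the right end. They are not integers, and $v_1-v_2$ is, up to sign, the degree of $p$ on large circles.

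We claim that $v_1,v_2$ have opposite signs and $|v_1|+|v_2|=1$. Otherwise both lifts sweep across a common closed arc $I\subset\partial V$ that avoids the images of the endpoints of $\beta$. Enlarge $\Delta$ so that $p$ avoids $I$ on $\beta\setminus\operatorname{int}\Delta$.

Let $S$ be the component containing $\operatorname{int}\Delta$ of the open subset $\operatorname{int}\Delta\cup p^{-1}(\operatorname{int}I)$ of $U$. Its closure misses the endpoints of $\beta$. Let $S_1,S_2$ be its parts in the two half-planes.

Fix $y\in\operatorname{int}I$ and $i\in\{1,2\}$. In each large half-annulus adjoining $\Delta$, the set $\{p=y\}$ separates the two straight sides. It therefore contains a continuum joining the two semicircles. So there are points $x_k\in S_i$ converging to some $x\in\partial U$ with $p(x)=y$.

By (P2), $\max_VD(x_k,\cdot)\to\infty$. Following $\psi$ from a maximum point until it leaves $V$ shows that $\max_{\partial V}D(x_k,\cdot)\to\infty$. By (P1), the maximum points on $\partial V$ converge to $y$. Thus, for every $T$, the open set
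$$\{y\in\operatorname{int}I:\ \sup_{S_i}D(\cdot,y)>T\}$$
is dense in $I$.

By Baire's theorem, for some $y_*\in I$ the function $D(\cdot,y_*)$ is unbounded above on both $S_1$ and $S_2$. By (P1), $f_{y_*}$ is bounded on $\beta$. Paths in $S$ joining high points of $S_1$ to high points of $S_2$ now contradict Proposition 8. This proves the claim.

So the degree is $\pm1$, and $p$ is onto. Choose orientations so that the degree is 1. By the claim, the counterclockwise increment of $p$ between two disjoint landing rays with different images lies in $(0,1)$. Hence $p$ preserves the cyclic order of any four such rays. The ends of disjoint crosscuts are unlinked, which proves the last assertion. ∎

**Lemma 11.** *Let $V'\subset V_1$ be John discs in $G$ with $o\in\operatorname{int}V'$. Let $x_2\in V'^*$ and $h=g_{x_2}$, and let $V_2\supset hV'$ be a John disc in $W^s(x_2)$. Suppose that, for some $w\in\partial V'$, we have $V_1=V'$ near $w$ and $V_2=hV'$ near $hw$. Then $V_1^*\cap V_2^*\neq\emptyset$, where $V_2^*\subset F$ is based at $x_2$.*

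*Proof.* By rebasing, $(hV')^*=V'^*$, and this domain contains both $V_1^*$ and $V_2^*$. Let $I\subset\partial V'$ be a small open arc around $w$. A point of $\partial V_1^*$ with pole in $I$ lies in $\partial V'^*$ and has the same pole there. The same holds for $V_2^*$, after identifying $hI$ with $I$.

Both pole maps are continuous and onto, and accessible points are dense. So there are crosscuts of $V_1^*$ and of $V_2^*$ whose endpoints have linked poles in $I$. Both are crosscuts of $V'^*$, so they meet by Lemma 10. ∎

## 8. Proof of Theorem D

We prove the mirror statement. Let $Z$ be a nontrivial component of the germs between stable leaves $G_1,G_2$, with projections $\pi_1,\pi_2$.

**Lemma 12.** *Let $\zeta:(0,1)\to Z$ be a path. Suppose each $\pi_i\zeta$ extends to $[0,1]$ as a parametrization of an arc or a Jordan curve $K_i$, and at least one $K_i$ is an arc. Then both are arcs, and $\zeta$ extends continuously to $[0,1]$.*

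*Proof.* Flow $G_2$ so that $o=\pi_1\zeta(\frac12)$ and $x_2=\pi_2\zeta(\frac12)$ lie on one unstable leaf. Let $h$ be the cell of $\zeta(\frac12)$.

By the Schoenflies theorem, there is a small disc $\Delta$ around $o$ that $K_1$ cuts into two halves, with $h(\Delta\cap K_1)=h\Delta\cap K_2$. At most one $K_i$ separates its leaf. So one open half lies in the unbounded component of $G_1\setminus K_1$ and has its image in the unbounded component of $G_2\setminus K_2$.

Take a John disc $V'\subset\operatorname{int}\Delta$ around $o$, so small that $x_2\in V'^*$. Since $h$ is bi-Lipschitz, $hV'$ is a John disc. Let $w$ be the first point of $V'$ on a path from $\partial\Delta$ to $o$ in the chosen half. Lemma 6, applied at $w$ and at $hw$, gives John discs $V_i$ that contain $K_i$ in their interiors and satisfy the hypotheses of Lemma 11.

A point $x\in V_1^*\cap V_2^*$ gives injective holonomy maps $g^{(i)}:V_i\to W^s(x)$ with $g^{(1)}=g^{(2)}h$ near $o$. By unique continuation, the germs along $\zeta$ are those of $(g^{(2)})^{-1}g^{(1)}$. This is an injective holonomy map defined near all of $K_1$. ∎

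*The projections are injective.* Remove from $Z$ the countably many germs lying on weak unstable leaves of closed orbits. The remainder is arcwise connected. If some $\pi_i$ is not injective, the remainder contains an arc whose endpoints have the same image. Pass to a minimal subarc on which one of the projections is not injective. Its two projections are arcs or Jordan curves, and at least one is a Jordan curve.

By Lemma 12, both are Jordan curves. The endpoints are then germs $(y,y',t)$ and $(y,y',t')$ with $t\ne t'$. So $\phi^{t-t'}$ preserves $W^u(y)$, which therefore contains a periodic point. This was excluded.

*No ray leaving $Z$ converges in both leaves.* Suppose one does. By injectivity, its limits lie outside $\pi_1Z$ and $\pi_2Z$. Erasing loops gives a ray whose two projections close up to arcs. By Lemma 12 it converges in $Z$, a contradiction.

*Conclusion.* By Lemma 2, $\hat G_i\setminus\pi_iZ$ has at most two components. By Lemma 4 and the preceding paragraph, each is a point. By Theorem 3, $\pi_iZ\ne G_i$. So $\pi_iZ$ is $G_i$ minus one point. The two finite punctures do not correspond to each other, again by the preceding paragraph. Hence each corresponds to $\infty$. ∎

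## 9. Proofs of Theorem A and its corollaries

We work in $\widetilde M$. Leaves lift homeomorphically, and holonomy maps on connected sets lift.

**The sphere.** For nearby points $x,x'$, Theorem D extends the local weak stable holonomy to a homeomorphism
$$h_{x'x}:\hat W^u(x)\to\hat W^u(x').$$
Trivial germs extend by fixing $\infty$. For nearby triples, $h_{x''x'}h_{x'x}=h_{x''x}$, by unique continuation on the complement of a finite set. Since $\widetilde M$ is simply connected, there are a 2-sphere $S$ with a $\Gamma$-action and equivariant identifications $\iota_x:\hat W^u(x)\to S$ with $\iota_{x'}h_{x'x}=\iota_x$.

Put
$$e^+(x)=\iota_x(x),\qquad e^-(x)=\iota_x(\infty).$$
Both maps are continuous. For $e^-$, this holds because the cell of $h_{x'x}$ exhausts $W^u(x)$ as $x'\to x$. The map $e^+$ is constant on weak stable leaves, and $e^-$ on weak unstable leaves.

By definition, $e^+:W^u(x)\to S\setminus\{e^-(x)\}$ is a homeomorphism. So is $e^-:W^s(x)\to S\setminus\{e^+(x)\}$. Indeed, it is injective because nontrivial holonomies move $\infty$. By Theorem 3, the puncture $q$ of the germ $(x,x',0)$ satisfies $d(x,q)\le C/d(x,x')$. Hence $e^-(x')\to e^+(x)$ as $x'\to\infty$ in $W^s(x)$. We obtain a continuous injection between 2-spheres, which must be a homeomorphism.

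**Part 2.** By moving along leaves, we see that $e=(e^-,e^+)$ maps $\widetilde M$ onto the space $S^{(2)}$ of distinct pairs.

Fix $\xi\in S$. The set $\{e^-\ne\xi\}$ is connected, because its complement locally lies in one weak unstable plaque, which has codimension two. On this set, the weak stable leaf through $\iota_x^{-1}(\xi)$ is a locally constant function of $x$, hence constant. So $\{e^+=\xi\}$ is a single weak stable leaf. Since $e^-$ is injective on stable leaves, each fibre of $e$ is a single orbit.

If $\phi^Tx=x$ in $\widetilde M$, then $e^+\phi^T=e^+$ forces $\phi^T$ to be the identity on $W^u(x)$, so $T=0$. By local product structure and invariance of domain, $e$ embeds small transversals as open sets. Thus $e$ is a principal $\mathbb R$-bundle, and
$$\widetilde M\cong S^{(2)}\times\mathbb R\cong TS^2\times\mathbb R\cong S^2\times\mathbb R^3.$$

**Part 1.** Let $S^{(3)}$ be the space of distinct triples. On pairs with $y\in W^s(x)\setminus\{x\}$, the map
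$$(x,y)\mapsto\big(e^-(x),\,e^-(y),\,e^+(x),\,\log d(x,y)\big)\in S^{(3)}\times\mathbb R$$
is a continuous bijection of 7-manifolds, hence a homeomorphism. So $S^{(3)}$ is equivariantly homeomorphic to the set of such pairs with $d(x,y)=1$. On that set $\Gamma$ acts properly discontinuously, with compact quotient $\Sigma$.

Bowditch's theorem [Bd] states that a group acting on a perfect metrizable compactum, properly discontinuously and cocompactly on distinct triples, is hyperbolic, and that the compactum is equivariantly its boundary. Hence $\Gamma$ is hyperbolic and $S=\partial\Gamma$.

**Part 3.** A closed orbit in the class of $\gamma$ lifts to an orbit with $\gamma x=\phi^Tx$ and $T>0$. Then $\gamma$ has infinite order. It acts on $S\setminus\{e^-(x)\}\cong W^u(x)$ as the contraction $\phi^{-T}\gamma$. So $e(x)$ is the pair formed by the repelling and attracting fixed points of $\gamma$, which proves uniqueness.

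Conversely, an element of infinite order in a hyperbolic group has such a pair of fixed points. It translates the corresponding orbit, and the same formula shows that the translation time is positive.

**Part 4.** This is the usual averaging argument; compare [Gh]. Identify the two groups and their boundaries. Principal $\mathbb R$-bundles have sections, so there is a continuous equivariant map $H:\widetilde M_1\to\widetilde M_2$ covering the identity of $S^{(2)}$. Write $H\phi_1^tx=\phi_2^{u(t,x)}Hx$.

The homeomorphisms $k_x=\iota_{Hx}^{-1}\iota_x:W^u(x)\to W^u(Hx)$ depend continuously on $x$ and satisfy $k_{\phi_1^tx}\phi_1^t=\phi_2^{u(t,x)}k_x$. If $d(x,y)=e^{-t}$, cocompactness gives $e^{u(t,x)}d(k_xx,k_xy)\ge c$. Hence $u(t,x)\to+\infty$ uniformly as $t\to+\infty$.

Choose $T>0$ with $u(T,\cdot)>0$, and put $\bar u(x)=\frac1T\int_0^Tu(t,x)\,dt$. The equivariant map $x\mapsto\phi_2^{\bar u(x)}Hx$ has derivative $u(T,x)/T\ge c$ along orbits. It descends to an orbit equivalence. ∎

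**Proof of Corollary B.** Alves [A1, Theorem 2] proves the following for a contact form $\alpha$ without contractible closed orbits. Count the free homotopy classes with nonzero cylindrical contact homology whose closed orbits are all simple, nondegenerate and of period at most $T$. If there are at least $e^{aT+b}$ of them for large $T$, then the Reeb flow of $f\alpha$ has entropy at least $a/\max f$.

By part 3, no closed orbit is contractible, and each simple closed orbit is alone in its class. That class therefore has homology of rank one. By Bowen's count of closed orbits [Bo], every $a<h_{\rm top}(\phi)$ is allowed. ∎

**Proof of Corollary C.** By part 1 and [OA], $\Gamma$ acts properly and cocompactly by isometries on $\mathbb H^3$, and $\partial\mathbb H^3=S$ equivariantly. An element of finite order that fixes two points of $S$ translates an orbit in $\widetilde M$, so it is trivial.

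Hence $\Gamma$ acts freely on the unit tangent bundle $T^1\mathbb H^3$, and its orientation-preserving subgroup is torsion-free. The quotient $\Gamma\backslash T^1\mathbb H^3$ is a closed 5-manifold with fundamental group $\Gamma$, and its geodesic flow is contact Anosov. Part 4 finishes the proof. ∎
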